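\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Sh}{\mathbb S}
\newcommand{\K}{\mathcal K}
\newcommand{\Quo}{\mathcal C}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\J}{\mathcal J}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\ssm}{\smallsetminus}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}

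\title[Profinite rigidity and the figure-eight knot]
{Profinite rigidity, twisted cohomology, and the figure-eight knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Bridson and Reid that the finite
quotients of its fundamental group single out the figure-eight knot
complement among compact 3-manifolds. The proof does not use the work of
Agol and Wise, or any separability theorem for surface subgroups. It rests
on one calculation in twisted cohomology and on classical number theory.
It also proves more: the figure-eight knot group is determined by its
finite quotients among all finitely generated, residually finite groups.
\end{abstract}

\maketitle

\section{Introduction}

How much of a 3-manifold can be recovered from the finite quotients of its
fundamental group? Bridson and Reid \cite{BR} showed that for the
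complement of the figure-eight knot the answer is: everything. The purpose
of this article is to give a simpler proof of their theorem.

We write $\K$ for the figure-eight knot, $\Sh^3\ssm\K$ for its compact
exterior, and $\Pi$ for $\pi_1(\Sh^3\ssm\K)$. The finite quotients of a
group $G$, up to isomorphism, form a set $\Quo(G)$. Our 3-manifolds may be
non-orientable and may have boundary; as in \cite{BR}, no boundary
component is a 2-sphere.

\begin{thmA}[Bridson--Reid]\label{main}
Every compact connected 3-manifold $M$ with $\Quo(\pi_1M)=\Quo(\Pi)$ is
homeomorphic to $\Sh^3\ssm\K$.
\end{thmA}

\begin{corollary}\label{knots}
A knot in $\Sh^3$ whose group has the same finite quotients as $\Pi$ is
isotopic to $\K$.
\end{corollary}

The hard part of the original proof is to show that $M$ fibres over the
circle. We avoid this step by ignoring the manifold until its fundamental
group has been identified. What we prove is therefore the following
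stronger statement.

\begin{thmA}\label{absolute}
Every finitely generated, residually finite group $\G$ with
$\Quo(\G)=\Quo(\Pi)$ is isomorphic to $\Pi$.
\end{thmA}

Let $\omega$ be a primitive cube root of unity. Riley \cite{Ri} embedded
$\Pi$ in $\PSL(2,\Z[\omega])$, and we shall see that reduction modulo $2$
defines a subgroup $\Delta$ of this Bianchi group that contains $\Pi$ with
index $2$. Theorem \ref{absolute} is deduced from the next result by an
elementary argument about free groups.

\begin{thmA}\label{rep}
Every finitely generated group $\G$ with $\Quo(\G)=\Quo(\Pi)$ has an
irreducible representation $\G\to\SL(2,\Z[\omega])$ whose image in
$\PSL(2,\Z[\omega])$ lies in $\Delta$.
\end{thmA}

Our plan of attack is that of Bridson, McReynolds, Reid and Spitler
\cite{BMRS}. One moves $p$-adic representations from one group to the
other through their common profinite completion, counts them to see that
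they come from a single arithmetic representation, and finishes with the
Hopf property. The count requires a group with very few irreducible
representations in $\SL(2,\C)$, and $\Pi$ has a whole curve of them. The
new idea here is to count only those representations $\sigma$ for which
\[
H^1\bigl(\Pi;\,\sigma\otimes(2+\sqrt3)^f\bigr)\neq0,
\]
where $f\colon\Pi\to\Z$ is abelianisation. This condition holds exactly
when $\sigma$ gives a meridian trace $2$, so it selects Riley's
representation and its complex conjugate. But it makes no mention of a
meridian, so it can be imposed on $\G$ as well. To compare the two
conditions we must first match the maps to $\Z$, and the same count in
dimension one achieves this.

Apart from standard algebra, Theorems \ref{absolute} and \ref{rep} use
Riley's theorem, Nielsen's description of $\Out(F_2)$, and the
local--global principle for quaternion algebras. To pass to Theorem
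\ref{main} we need Stallings' fibration theorem and two consequences of
geometrisation: residual finiteness and the Poincar\'e conjecture.

By comparison, the proof in \cite{BR} draws on the theorems of Agol
\cite{Ag} and Wise \cite{Wi}, a strengthened form of the separability of
embedded surfaces \cite{PW}, controlled Dehn filling, $L^2$-Betti numbers
and cohomological goodness. Boileau and Friedl \cite{BF} detect fibring
independently, by means of twisted Alexander polynomials and a vanishing
theorem \cite{FV} that depends on Wise's work. There are now far-reaching
extensions, to fibring in general \cite{JZ}, to two-bridge links
\cite{CX}, and to all lattices in $\PSL(2,\C)$ compared with one another
\cite{Xu2}. To our knowledge, every previous route to Theorem \ref{main}
passes through the Agol--Wise theory. Theorem \ref{absolute} appears to be
new. It is a case of \cite[Question 4.3]{Re}, and Ueki \cite[\S2.1]{Ue3}
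records that no punctured-torus bundle group was known to be rigid in this
absolute sense.

\medskip
\noindent{\bf Remark:} Several of our ingredients are known, although we
prove them here. Twisted homology is used as a profinite invariant in
\cite{BF,Ue1,Ue2,Li}, and cohomology jump loci in \cite{Su}. The
polynomial computed in Proposition \ref{p:coh}(2) is the twisted Alexander
polynomial of $\K$; cf.\ \cite{KM,DFJ}. Proposition \ref{p:regular} says
that a profinite isomorphism is \emph{regular} in the sense of \cite{BF}.
Results of this kind are due to Xu \cite{Xu1} and Hanany \cite{Ha},
building on work of Ueki and Liu; our case needs only a size estimate.
Finally, Lemma \ref{l:trace3} and the identification of the fibre in
\S\ref{s:manifold} follow the closing steps of \cite{BR}.

\section{Preliminaries concerning profinite completions}

\subsection{Basics}
The following facts can be found in \cite{RZ}. Two finitely generated
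groups have the same finite quotients if and only if their profinite
completions are isomorphic as topological groups \cite{DFPR}, and they
then have isomorphic abelianisations. A homomorphism from $G$ to a
profinite group extends uniquely to a continuous homomorphism on $\wh G$.
If $G$ is finitely generated, every continuous epimorphism
$\wh G\to\wh G$ is injective (the Hopf property).

For the rest of this section, $G_1$ and $G_2$ are finitely generated
groups whose completions have been identified with one profinite group
$P$. Each has dense image in $P$, and ``restriction to $G_i$'' means
composition with $G_i\to P$.

\subsection{Transferring representations}
The letter $\iota$ will always denote a field isomorphism
$\C\to\overline\Q_p$, for some prime $p$. Both fields are algebraically
closed of transcendence degree $2^{\aleph_0}$, so every embedding of a
finitely generated subfield of $\C$ in $\overline\Q_p$ extends to such an
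$\iota$.

Call $\sigma\colon G_1\to\GL(n,\C)$ \emph{$\iota$-integral} if all the
matrices $\iota\sigma(g)$ have entries integral over $\Z_p$. As $G_1$ is
finitely generated, these matrices then lie in $\GL(n,R)$, where $R$ is
the ring of integers of a finite extension $E$ of $\Q_p$. This group is
profinite, so $\iota\sigma$ extends to a continuous homomorphism
$\theta\colon P\to\GL(n,R)$. The \emph{transfer} of $\sigma$ is
\[
\sigma^\iota=\iota^{-1}\circ\theta|_{G_2}\colon G_2\to\GL(n,\C).
\]
Since $\theta$ is determined by its restriction to either group, transfer
is a bijection between the $\iota$-integral representations of $G_1$ and
those of $G_2$. It commutes with tensor products.

\begin{lemma}\label{l:transfer}
Let $\sigma$ and $\tau$ be $\iota$-integral representations of $G_1$.
\begin{enumerate}
\item $\sigma$ is trivial, is irreducible, or has determinant $1$, if and
only if the same is true of $\sigma^\iota$.
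\item If $\sigma$ and $\tau$ are irreducible, then $\sigma\cong\tau$ if
and only if $\sigma^\iota\cong\tau^\iota$.
\item $\dim H^1(G_1;\sigma)=\dim H^1(G_2;\sigma^\iota)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Triviality, having determinant $1$, and equality of characters all pass
between $G_i$ and $P$ by continuity. Linear subspaces of $M_n(E)$ are
closed, so $\theta(G_1)$ and $\theta(G_2)$ have the same $E$-span, and
irreducibility means that this span is $M_n(E)$. As irreducible
representations are determined by their characters, we have (1) and (2).

A cocycle is determined by its values on a finite generating set, and
these are subject to linear equations over $E$. So in (3) we may use
coefficients in $E^n$, and after scaling, any given cocycle
$c\colon G_i\to E^n$ takes values in $R^n$. Then $(c,\theta)$ is a
homomorphism from $G_i$ to the profinite group $R^n\rtimes\GL(n,R)$, so it
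extends uniquely to $P$. Thus, for $i=1,2$, restriction is a linear
isomorphism from the continuous cocycles $P\to E^n$ to the cocycles
$G_i\to E^n$. It matches coboundaries with coboundaries.
\end{proof}

\subsection{Counting representations}
The next lemma is a weak form of Cassels' embedding theorem \cite{Ca}.

\begin{lemma}\label{l:embed}
Given finitely many complex representations of a finitely generated group,
there exist $p$ and $\iota$ for which all of them are $\iota$-integral.
\end{lemma}

\begin{proof}
Let $S\subset\C$ be the finite set of matrix entries of the generators and
their inverses, and let $z_1,\dots,z_d$ be a transcendence basis of
$\Q(S)$. There is a non-zero $q\in\Z[z_1,\dots,z_d]$ such that every
element of $qS$ is integral over $\Z[z_1,\dots,z_d]$. Choose integers
$k_i$ with $q(k_1,\dots,k_d)\neq0$ and a prime $p$ that does not divide
this number. The sets $k_i+p\Z_p$ are uncountable, so we can choose
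algebraically independent elements $\zeta_i\in k_i+p\Z_p$. Extend
$z_i\mapsto\zeta_i$ to $\iota$. Then $\iota(qS)$ is integral over $\Z_p$
and $\iota(q)\in\Z_p^\times$.
\end{proof}

\begin{proposition}\label{p:count}
For $i=1,2$, let $\J_i$ be a set of isomorphism classes of irreducible
complex representations of $G_i$. Suppose that
\begin{enumerate}
\item for every $\iota$ and every $\iota$-integral irreducible
representation $\sigma$ of $G_1$, we have $\sigma\in\J_1$ if and only if
$\sigma^\iota\in\J_2$;
\item $\J_1$ is represented by finitely many pairwise non-isomorphic
representations $\sigma_1,\dots,\sigma_m$ whose entries are algebraic
integers.
\end{enumerate}
Then $|\J_2|=m$, and $\J_2=\{\sigma_1^\iota,\dots,\sigma_m^\iota\}$ for
\emph{every} $p$ and $\iota$.
\end{proposition}

\begin{proof}
By Lemmas \ref{l:embed} and \ref{l:transfer}, any finite subset of $\J_2$
is carried injectively into $\J_1$ by a suitable transfer. Hence
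$|\J_2|\le m$. On the other hand, the $\sigma_j$ are $\iota$-integral for
every $\iota$, and their transfers are $m$ distinct members of $\J_2$.
\end{proof}

\section{The group $\Pi$}

\subsection{The free-by-cyclic structure}
We start from the usual presentation
\[
\Pi=\langle x,y\mid yxy^{-1}xy=xyx^{-1}yx\rangle .
\]
Put $a=x^{-1}y$ and $b=y^{-1}xyx^{-1}$. The relation then reads $xb=by$,
so $y$ is conjugate to $x$. Eliminating $y=xa$ gives
\[
\Pi=\langle x,a,b\mid xax^{-1}=ab,\ xbx^{-1}=bab\rangle
=F\rtimes\langle x\rangle,
\]
where $F$ is free on $a$ and $b$. The action of $x$ on $H_1(F;\Z)$ is by
\[
\Phi=\begin{pmatrix}1&1\\1&2\end{pmatrix},
\]
which has characteristic polynomial $T^2-3T+1$ and eigenvalues
$\e^{\pm1}$, where $\e=(3+\sqrt5)/2$. Since $\det(\Phi-I)=-1$, we have
$F=[\Pi,\Pi]$ and $H_1(\Pi;\Z)\cong\Z$.

\begin{lemma}\label{l:trace3}
Every $\Psi\in\GL(2,\Z)$ with characteristic polynomial $T^2-3T+1$ is
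conjugate to $\Phi$. Any semidirect product $F_2\rtimes\Z$ in which the
generator of $\Z$ acts on $H_1(F_2;\Z)$ by such a matrix is isomorphic to
$\Pi$.
\end{lemma}

\begin{proof}
The matrix $\Psi$ makes $\Z^2$ a torsion-free module of rank one over the
principal ideal domain $\Z[\e]=\Z[(1+\sqrt5)/2]$, and there is only one
such finitely generated module. The second assertion follows from
Nielsen's theorem that $\Out(F_2)\to\GL(2,\Z)$ is an isomorphism.
\end{proof}

\subsection{Twisted cohomology}
Let $G$ be a group with infinite cyclic abelianisation
$f\colon G\to\Z$. Write $G'=[G,G]$ and choose $s\in G$ with $f(s)=1$. For
$\mu\in\C^\times$ let $\mu^f$ be the one-dimensional representation
$g\mapsto\mu^{f(g)}$; every one-dimensional representation has this form.
For any $G$-module $W$ there is an inflation--restriction sequence
\begin{equation}\tag{$\dagger$}\label{infres}
0\to H^1(\Z;W^{G'})\to H^1(G;W)\to H^1(G';W)^{s}\to0 .
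\end{equation}
Its first term vanishes if $W^{G'}=0$, or if $W=\mu^f$ with $\mu\ne1$.
For $\Pi$ we take $s=x$.

\begin{proposition}\label{p:coh}
Let $\mu\in\C^\times$.
\begin{enumerate}
\item If $\mu\ne1$, then $H^1(\Pi;\mu^f)\neq0$ if and only if
$\mu=\e^{\pm1}$.
\item If $\sigma\colon\Pi\to\SL(2,\C)$ is irreducible, then
$H^1(\Pi;\sigma\otimes\mu^f)\neq0$ if and only if
$\mu+\mu^{-1}=2\tr\sigma(x)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $V$ be the trivial module $\C$ in case (1), and the module $\C^2$
defined by $\sigma$ in case (2). In the latter case $V^F=0$, because
$V^F$ is a submodule and $\sigma$ does not factor through $\Z$. The
element $x^{-1}$ acts on cocycles $c\colon F\to V$ by
$(Sc)(g)=x^{-1}c(xgx^{-1})$, and twisting by $\mu^f$ replaces $S$ with
$\mu^{-1}S$. So by \eqref{infres}, $H^1(\Pi;V\otimes\mu^f)\neq0$ if and
only if $\mu$ is an eigenvalue of $S$ on $H^1(F;V)$.

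Identify the space of cocycles with $V\oplus V$ by
$c\mapsto(c(a),c(b))$. We have $c(ab)=c(a)+ac(b)$ and
$c(bab)=bc(a)+(1+ba)c(b)$, so
\[
S=\begin{pmatrix}x^{-1}&0\\0&x^{-1}\end{pmatrix}
\begin{pmatrix}1&a\\b&1+ba\end{pmatrix}.
\]
In case (1) there are no non-zero coboundaries and $S=\Phi$.

In case (2), a block row operation shows that $\det S=1$. The relation
$xbx^{-1}=bab$ gives $x^{-1}ba=bx^{-1}b^{-1}$, whence
$\tr S=3\tr\sigma(x)$. The coboundaries form a copy of $V$ on which $S$
acts as $\sigma(x)^{-1}$. Therefore the characteristic polynomial of $S$
on the 2-dimensional quotient $H^1(F;V)$ is $T^2-2\tr\sigma(x)\,T+1$.
\end{proof}

\subsection{Riley's representation}
Put $\beta=2+\sqrt3$, an algebraic unit with $\beta+\beta^{-1}=4$. For
$G$ as above, we define two sets of isomorphism classes of
representations:
\begin{align*}
\A(G)&=\{\mu^f \mid \mu\neq1,\ H^1(G;\mu^f)\neq0\},\\
\X(G)&=\{\sigma\colon G\to\SL(2,\C)\text{ irreducible}\mid
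H^1(G;\sigma\otimes(\beta^f\oplus\beta^{-f}))\neq0\}.
\end{align*}
The group $\Aut(\C)$ of field automorphisms acts on each of these sets,
since it preserves the pair $\{\beta,\beta^{-1}\}$. Proposition
\ref{p:coh}(1) says that $\A(\Pi)=\{\e^f,\e^{-f}\}$.

\begin{corollary}\label{c:two}
$\X(\Pi)$ has exactly two members, namely the representation
\[
\rho_0(x)=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad
\rho_0(y)=\begin{pmatrix}1&0\\-\omega&1\end{pmatrix}
\]
and its complex conjugate $\bar\rho_0$.
\end{corollary}

\begin{proof}
By Proposition \ref{p:coh}(2), $\X(\Pi)$ consists of the irreducible
$\sigma$ with $\tr\sigma(x)=2$. As $y$ is conjugate to $x$, this means
that $\sigma(x)$ and $\sigma(y)$ are unipotent with no common eigenvector.
In a suitable basis they are
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\u&1\end{smallmatrix}\right)$ with $u\neq0$,
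and $u=\tr\sigma(xy)-2$ depends only on the class of $\sigma$. The two
sides of the relation of $\Pi$ become
\[
\begin{pmatrix}1+u-u^2&2-u\\u(1-u^2)&1+u-u^2\end{pmatrix}
\quad\text{and}\quad
\begin{pmatrix}1+u-u^2&1-u^2\\u(2-u)&1+u-u^2\end{pmatrix}.
\]
These agree exactly when $u^2-u+1=0$, that is, when $u$ is $-\omega$ or
$-\bar\omega$.
\end{proof}

Riley \cite{Ri} proved that \emph{$\rho_0$ induces an isomorphism from
$\Pi$ onto a subgroup of index $12$ in $\PSL(2,\Z[\omega])$}; see also
\cite[\S1.4]{MR}. We identify $\Pi$ with this subgroup.

Reduction modulo $2$ maps $\PSL(2,\Z[\omega])$ onto
$\SL(2,\F_4)\cong A_5$, since the latter is generated by elementary
matrices. In $\SL(2,\F_4)$, the elements of trace $0$ have order at most
$2$, those of trace $1$ have order $3$, and those of trace $\omega$ or
$\omega^2$ have order $5$. The images of $x$ and $y$ are involutions whose
product has trace $\omega$. So the image $D$ of $\Pi$ is dihedral of order
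$10$, and its set of traces is $\{0,\omega,\omega^2\}$.

Define $\Delta<\PSL(2,\Z[\omega])$ to be the preimage of $D$. It has
index $6$ and contains $\Pi$, so $[\Delta:\Pi]=2$.

\section{Groups with the same profinite completion as $\Pi$}\label{s:regular}

In this section and the next, $\G$ is a finitely generated group with
$\Quo(\G)=\Quo(\Pi)$, and we fix an identification $\wh\G=\wh\Pi=P$. Both
groups have abelianisation $\Z$. The maps $f_\Pi\colon\Pi\to\Z$ and
$f_\G\colon\G\to\Z$ extend to two continuous maps $P\to\wh\Z$, each of
which is an abelianisation of the profinite group $P$. Hence
\[
f_\Pi=v\,f_\G\quad\text{on }P,\qquad\text{for some }v\in\wh\Z^\times .
\]
We shall show that $v=\pm1$. Note that the power $\Phi^v$ is defined in
the profinite group $\GL(2,\wh\Z)$.

\begin{lemma}\label{l:unit}
If $v\in\wh\Z^\times$ and $\tr\Phi^v$ lies in $\Z\subset\wh\Z$, then
$v=\pm1$.
\end{lemma}

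\begin{proof}
Let $t=\tr\Phi^v$. For $n\geq2$ consider the integer
$m_n=(\e^n-\e^{-n})/(\e-\e^{-1})$. Diagonalising $\Phi$ shows that
$\Phi^n-\Phi^{-n}=m_n(\Phi-\Phi^{-1})$, so $\Phi^{2n}\equiv I\pmod{m_n}$.

Write $v\equiv\pm k\pmod{2n}$ with $0\le k\le n$. As $v$ is a unit, $k$ is
prime to $n$; in particular $k\le n-1$. Now
$\tr\Phi^k\equiv t\pmod{m_n}$, while for all large $n$
\[
|\tr\Phi^k-t|\le\e^{n-1}+1+|t|<m_n ,
\]
because $\e>\e-\e^{-1}$. Hence $\tr\Phi^k=t$ for all large $n$. Since
$\tr\Phi^k$ is strictly increasing in $k\geq0$, the number $k$ is the same
for all large $n$, and being prime to all of them it equals $1$. So
$v\equiv\pm1\pmod{2n}$ for all large $n$. One sign occurs for infinitely
many factorials $n$, and therefore $v=\pm1$.
\end{proof}

\begin{proposition}\label{p:regular}
After changing the sign of $f_\G$ if necessary, $f_\Pi$ and $f_\G$ are
restrictions of the same map $f\colon P\to\wh\Z$. Moreover
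$\A(\G)=\{\e^f,\e^{-f}\}$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:transfer}, Proposition \ref{p:count} applies to $\A(\Pi)$
and $\A(\G)$. So $\A(\G)$ has two members $\alpha_1^{f_\G}$ and
$\alpha_2^{f_\G}$, and for every $p$ and $\iota$
\[
\{\iota(\alpha_1),\iota(\alpha_2)\}=\{\iota(\e)^v,\iota(\e)^{-v}\}.
\]
The number $t=\alpha_1+\alpha_2$ is fixed by $\Aut(\C)$, so it is
rational. For every $p$, it equals $\iota(\e)^v+\iota(\e)^{-v}$, which is
the image of $\tr\Phi^v$ in $\Z_p$. Thus $t\in\Z$ and $\tr\Phi^v=t$. Lemma
\ref{l:unit} gives $v=\pm1$, and then
$\{\alpha_1,\alpha_2\}=\{\e,\e^{-1}\}$.
\end{proof}

Fix $s\in\G$ with $f(s)=1$. The following argument goes back to Milnor
\cite{Mi}.

\begin{corollary}\label{c:alex}
$H_1(\G';\C)$ is finite-dimensional, and every eigenvalue of $s$ on it is
$\e$ or $\e^{-1}$.
\end{corollary}

\begin{proof}
Since $\G$ is finitely generated, $H_1(\G';\C)$ is a finitely generated
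module over the principal ideal domain $\C[s^{\pm1}]$. Its homomorphisms
to $\C[s^{\pm1}]/(s-\mu)$ form the space $H^1(\G';\mu^f)^s$. By
\eqref{infres}, this space is $H^1(\G;\mu^f)$ when $\mu\neq1$, and it is
zero when $\mu=1$ because $H^1(\G;\C)=\C$. So it vanishes unless
$\mu=\e^{\pm1}$. Now apply the structure theorem for modules.
\end{proof}

\section{The proof of Theorems \ref{absolute} and \ref{rep}}

\subsection{The proof of Theorem \ref{rep}}
By Proposition \ref{p:regular}, every transfer takes the representation
$\beta^{\pm f}$ of $\Pi$ to the representation $\beta^{\pm f}$ of $\G$.
Lemma \ref{l:transfer} and Corollary \ref{c:two} therefore allow us to
apply Proposition \ref{p:count} to $\X(\Pi)$ and $\X(\G)$. We conclude
that $\X(\G)$ has exactly two members. Let $\rho$ be one of them. Then:

\smallskip
\begin{itemize}
\item[$(*)$] \emph{For every $p$ and $\iota$, the representation
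$\iota\rho$ is conjugate to $\theta|_\G$, where
$\theta\colon P\to\SL(2,\Z_p[\omega])$ is the continuous extension of
$\iota\rho_0$ or of $\iota\bar\rho_0$.}
\end{itemize}
\smallskip

\noindent In particular, $\iota(\tr\rho(\G))$ has the same closure as
$\tr\theta(\Pi)$. The three steps that follow are of the kind used in
\cite{Ba} and \cite{BMRS}.

\medskip
\noindent\emph{The trace field.} Let $K$ be the field generated by
$\tr\rho(\G)$. The orbit of $\rho$ under $\Aut(\C)$ has at most two
members, so the automorphisms of $\C$ have at most two restrictions to
$K$. Thus $[K:\Q]\le2$.

Every finite place of $K$ is induced by some $\iota$. By $(*)$, the traces
of $\rho$ are integral at that place. Moreover the completion of $K$ there
is $\Q_p(\omega)$, since $\tr\theta(xy)$ is $2-\omega$ or $2-\omega^2$.
Taking $p=2$ shows that $K\ne\Q$, and no prime other than $3$ ramifies in
$K$. The only such quadratic field is $\Q(\omega)$. So $K=\Q(\omega)$ and
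$\tr\rho(\G)\subset\Z[\omega]$.

\medskip
\noindent\emph{An integral model.} As $\rho$ is irreducible, $\rho(\G)$
contains a basis of $M_2(\C)$. The dual basis with respect to the trace
form consists of $K$-linear combinations of this basis, and every element
of $\rho(\G)$ is a $\Z[\omega]$-linear combination of the dual basis.
Hence the $K$-span $B$ of $\rho(\G)$ is a quaternion algebra over $K$, and
the $\Z[\omega]$-span $\Lambda$ of $\rho(\G)$ is a finitely generated
module.

By $(*)$, for each finite place $\mathfrak p$ there is a $K$-algebra
homomorphism $B\to M_2(K_{\mathfrak p})$, so $B$ splits over
$K_{\mathfrak p}$. The infinite place of $K$ is complex. A quaternion
algebra over a number field that splits over every completion is split
\cite[\S2.7]{MR}, so $B\cong M_2(K)$. This isomorphism extends to an
automorphism of $M_2(\C)$, which is inner, so we may assume that
$\rho(\G)\subset\SL(2,K)$. The lattice $\Lambda\cdot\Z[\omega]^2$ in $K^2$
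is $\G$-invariant, and it is free because $\Z[\omega]$ is a principal
ideal domain. After a change of basis,
$\rho(\G)\subset\SL(2,\Z[\omega])$.

\medskip
\noindent\emph{Reduction modulo $2$.} By $(*)$ with $p=2$, the set of
traces of $\rho(\G)$ modulo $2$ is $\{0,\omega,\omega^2\}$. So the image
of $\G$ in $\SL(2,\F_4)\cong A_5$ contains an element of order $5$ and
none of order $3$. Such a subgroup of $A_5$ lies in the normaliser of a
Sylow $5$-subgroup, that is, in a conjugate of $D$. Lifting the
conjugating element to $\SL(2,\Z[\omega])$, we arrange that the projective
image of $\rho$ lies in $\Delta$. \qed

\subsection{The proof of Theorem \ref{absolute}}
Let $H<\Delta$ be the image of $\G$ under the representation of Theorem
\ref{rep}, and let $N=[H,H]$. We shall prove that $H\cong\Pi$. The group
$H/N$ is cyclic, generated by the image of $s$. By irreducibility $H$
itself is not cyclic, so $N\neq1$.

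First we show that $N$ is free. Since $\Pi$ has index $2$ in $\Delta$, its
commutator subgroup $F$ is normal in $\Delta$. The quotient $\Delta/F$ has
an infinite cyclic subgroup of index $2$, so it is $\Z$, $\Z\times\Z/2$,
or the infinite dihedral group. Every non-cyclic subgroup of these groups
maps onto $(\Z/2)^2$, and $H$ does not. So $H$ has cyclic image in
$\Delta/F$. Hence $N\subset F$, and $N$ is free.

Next, $\G'$ maps onto $N$. By Corollary \ref{c:alex}, $H_1(N;\C)$ is
finite-dimensional, so the free group $N$ has finite rank $r\geq1$. By the
same corollary, $s$ acts on $H_1(N;\Z)=\Z^r$ by a matrix whose eigenvalues
lie in $\{\e,\e^{-1}\}$. Its characteristic polynomial has integer
coefficients, so it is a power of $T^2-3T+1$. In particular $r\ge2$. The
matrix has infinite order, so $H/N$ is infinite and $H=N\rtimes\Z$.

Now let $m$ be the order of the action of $s$ on $H_1(N;\F_2)$, and
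consider the finite quotient $Q=H_1(N;\F_2)\rtimes\Z/m$ of $H$. Its
commutator subgroup is the image of $N$, which is $(\Z/2)^r$. But
$Q\in\Quo(\G)=\Quo(\Pi)$, so $[Q,Q]$ is a quotient of the 2-generator
group $F$. Thus $r=2$, and Lemma \ref{l:trace3} gives $H\cong\Pi$.

We have found an epimorphism $\G\to\Pi$. It induces a continuous
epimorphism between the isomorphic groups $\wh\G$ and $\wh\Pi$, which is
injective by the Hopf property. If $\G$ is residually finite then it
embeds in $\wh\G$, so $\G\to\Pi$ is an isomorphism. \qed

\section{Profinite rigidity for the figure-eight knot complement}\label{s:manifold}

We need three standard theorems about a compact connected 3-manifold $M$.
The first two depend on geometrisation; see \cite{AFW}.
\begin{enumerate}
\item $\pi_1M$ is residually finite \cite{He2}.
\item If $M$ is closed and simply connected, then it is $\Sh^3$.
\item Suppose that $M$ is irreducible and contains no two-sided projective
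plane. If an epimorphism $\pi_1M\to\Z$ has finitely generated kernel, then
it is induced by a fibration of $M$ over the circle with compact connected
fibre \cite{St}, \cite[Chapter 11]{He1}.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{main}]
By (1) and Theorem \ref{absolute}, $\pi_1M\cong\Pi$. This group is
torsion-free, so $M$ contains no two-sided projective plane. It is not
cyclic. Nor is it a non-trivial free product, for by Grushko's theorem it
would then be $\Z*\Z$, whose abelianisation is not cyclic. So every
2-sphere in $M$ bounds a simply connected submanifold. As $\partial M$
contains no spheres, this submanifold is a ball, by (2). Thus $M$ is
irreducible.

By (3), $M$ fibres over the circle with a compact fibre $\Sigma$ such that
$\pi_1\Sigma=F$, and the monodromy has characteristic polynomial
$T^2-3T+1$ on $H_1(\Sigma;\Z)$. No non-zero class in $H_1(\Sigma;\Q)$ has
a finite orbit under the monodromy, so every boundary circle of $\Sigma$
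is rationally null-homologous. This rules out the pair of pants, the
one-holed Klein bottle and the two-holed projective plane. Hence $\Sigma$
is the one-holed torus.

A homeomorphism of the one-holed torus is determined up to isotopy by its
action on homology. So by Lemma \ref{l:trace3}, $M$ is the one-holed torus
bundle with monodromy $\Phi$. The same reasoning applies to
$\Sh^3\ssm\K$, so the two manifolds are homeomorphic.
\end{proof}

Corollary \ref{knots} follows, because knots are determined up to
reflection by their exteriors \cite{GL} and $\K$ is isotopic to its mirror
image.

\section{Related results}

The Gieseking manifold is the one-holed torus bundle with monodromy
$\Psi=\left(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\right)$. Bridson
and Reid also recognise it among 3-manifolds, and Theorem \ref{absolute}
removes that restriction.

\begin{corollary}
Let $G=F_2\rtimes_\Psi\Z$. Every finitely generated, residually finite
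group $\G$ with $\Quo(\G)=\Quo(G)$ is isomorphic to $G$.
\end{corollary}

\begin{proof}
Both groups have abelianisation $\Z$, so each has a unique subgroup of
index $2$, and these subgroups have isomorphic completions. The subgroup
of $G$ is isomorphic to $\Pi$, by Lemma \ref{l:trace3}. By Theorem
\ref{absolute}, so is the subgroup $\G_2$ of $\G$. Since
$\G_2/\G'\cong\Z$, we have $\G'=[\G_2,\G_2]\cong F_2$. Thus
$\G=F_2\rtimes_\Theta\Z$, where $\Theta\in\GL(2,\Z)$ satisfies
$3=\tr\Theta^2=(\tr\Theta)^2-2\det\Theta$. This forces $\det\Theta=-1$ and
$\tr\Theta=\pm1$. Inverting $\Theta$ if necessary, we may assume that its
characteristic polynomial is $T^2-T-1$. The proof of Lemma \ref{l:trace3}
now shows that $\G\cong G$.
\end{proof}

\begin{remark}
The paper \cite{BR} also contains a fibring theorem for 3-manifolds with
first Betti number $1$ whose groups have the finite quotients of an
arbitrary group $F_r\rtimes\Z$. We have neither used nor reproved that
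theorem. Our argument depends on the arithmetic of $\Pi$, in particular on
the ring $\Z[\omega]$ and the group $\Delta$.
\end{remark}

\end{document}
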